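# Dependent multiple choice does not imply countable choice in ZF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZF in which every well-ordered family of nonempty sets has a multiple choice function, while a countable family of pairs has no infinite partial choice function. Hence, in ZF, dependent multiple choice does not imply dependent choice, and countable multiple choice does not imply countable choice. Neither Urysohn's lemma nor the Baire category theorem for compact Hausdorff spaces implies countable choice for pairs.

## 1. Introduction

A *multiple choice function* for a family (Y_i) of nonempty sets assigns to each i a nonempty finite subset of Y_i. A relation R is *serial* on A if every x ∈ A has an R-successor in A. We use the following principles.

- **MC**, **MC_WO**, **CMC**: multiple choice functions exist for all families, for ordinal-indexed families, and for countable families, respectively.
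- **AC_WO**, **CC**, **CC_fin**: choice functions exist for ordinal-indexed families, for countable families, and for countable families of finite sets, respectively.
- **DC**: every serial relation on a nonempty set has an infinite path.
- **DMC** (dependent multiple choice): if R is serial on A ≠ ∅, there are nonempty finite sets S_0, S_1, … ⊆ A such that each x ∈ S_k has an R-successor in S_{k+1}.

### Previous results

Blass [2] introduced DMC and showed that it implies Urysohn's lemma. Fossy and Morillon [4] proved that DMC is equivalent to the Baire category theorem for compact Hausdorff spaces. The Baire category theorem for complete metric spaces is equivalent to DC (Blair [1]), as is the version for products of compact Hausdorff spaces (Herrlich and Keremedis [7]). Tachtsis [13] showed that CC does not imply Urysohn's lemma.

It is easy to see that DC is equivalent to DMC + CC_fin, and that CC is equivalent to CMC + CC_fin. The problem is whether CC_fin can be dropped:

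> In ZF, does DMC imply DC? Does CMC imply CC?

The best previous results known to me require atoms. The second Fraenkel model of ZFA satisfies MC and contains a countable family of pairs without a choice function [9, Chapters 4 and 9]. This theory cannot be transferred to ZF, where MC implies AC [9, Theorem 9.1]. To my knowledge both questions have remained open in ZF. See [8] for background on these principles.

### New results

**Theorem A.** If ZF is consistent, then so is ZF + MC_WO + DMC together with the statement:

(R) There is a sequence (P_n)_{n<ω} of two-element sets such that no infinite subsequence has a choice function.

Under (R), the set ⋃_n({n} × P_n) is an infinite Dedekind-finite countable union of pairs. Also, the tree of finite choice sequences has no infinite branch. With [2, 4] we obtain the following.

**Corollary B.** Assume ZF is consistent. Over ZF, the conjunction of MC_WO, DMC, CMC, Urysohn's lemma and the Baire category theorem for compact Hausdorff spaces implies none of:

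- DC, CC, or countable choice for pairs;
- the countable union theorem or König's lemma;
- the statement that every infinite set is Dedekind-infinite.

In particular, both questions have negative answers. The Baire category theorem for compact Hausdorff spaces is strictly weaker than the one for complete metric spaces.

Section 7 shows that Theorem A is sharp in three directions.

### Method

Multiple choice resembles the *blurring* of Kirst and Zeng [11], whose term we borrow. They replace a witness by a small set that contains one, and collect such blurs for all requirements in a single environment. This splits DC into a blurred principle and choice inside the blur. Their blurs are enumerated by ω, so the splitting is visible only in constructive logic. We use ordinal-indexed sequences of unordered finite sets, for which the splitting makes sense in ZF.

Foundation is the obstacle. A symmetry that swaps two sets must move one of their elements, so repeated blurring pushes the symmetry down the cumulative hierarchy until it disappears. We show that one round of blurring need cost only one level (Lemma 2). We then place the n-th pair n+3 levels above a family of Cohen reals. Each set in the model uses at most n rounds at the n-th pair, for all but finitely many n.

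Several known ideas are used: Jensen's proof that AC_WO implies DC [9, Chapter 8], Gaifman's iterated ultrapowers [5], and generic chains in ω^ω in the style of Hechler [6]. We also use the argument for AC_WO from bounded supports in ℚ, which Zapletal [14] systematizes as "cofinal orbits". Monro's iterated generic sets [12] and Cohen's model with an automorphism of order two [3] motivated the use of levels.

## 2. Blurred enumerations

This section is in ZF. A *blurred enumeration* of a set W is an ordinal-indexed sequence of finite sets, called blocks, whose union is W.

**Lemma 1.**

(a) If a set with a blurred enumeration meets every Y_i, then (Y_i) has a multiple choice function.

(b) If R is serial on a nonempty set W with a blurred enumeration, then the conclusion of DMC holds for R.

(c) MC_WO implies DMC.

*Proof.* (a) Intersect Y_i with the first block that meets it.

(b) Let S_0 be a singleton in W. Let S_{k+1} be the union, over x ∈ S_k, of the first block containing an R-successor of x.

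(c) We adapt Jensen's argument. Let R be serial on A ≠ ∅, and let 𝒲 be the set of subsets of A that have a blurred enumeration. It is closed under taking subsets and under adding a point.

Given an ordinal-indexed family of nonempty sets 𝒲_ξ ⊆ 𝒲, some member of 𝒲 includes a member of each 𝒲_ξ. Indeed, use MC_WO to select for each ξ a nonempty finite set of blurred enumerations of members of 𝒲_ξ, all of the least possible length. Take their termwise union, and concatenate over ξ.

Suppose R is serial on no nonempty member of 𝒲. Then for W ∈ 𝒲, every nonempty subset of W has an element with no successor in that subset. So we can define ranks

ρ_W(x) = sup{ρ_W(y)+1 : y ∈ W, x R y}  (x ∈ W).

If W ⊆ W′, then ρ_W ≤ ρ_{W′} on W. Fix x, and apply the preceding paragraph to the nonempty sets of the form {W ∈ 𝒲 : x ∈ W, ρ_W(x) = ξ}. It follows that the values ρ_W(x) have a maximum ρ(x).

If x R y, take W with ρ_W(y) = ρ(y), and put W′ = W ∪ {x}. Then

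ρ(x) ≥ ρ_{W′}(x) > ρ_{W′}(y) ≥ ρ(y).

This is impossible when ρ(x) is minimal. So R is serial on some nonempty member of 𝒲, and (b) applies. ∎

## 3. Mirrors

Sections 3 and 4 take place in a model V of ZFC.

A *levelled graph* is a set with a level function ℓ into ω and a relation ◁ such that x ◁ y implies ℓ(y) = ℓ(x)+1. Subgraphs are always induced, and isomorphisms preserve levels. Finite levelled graphs have countably many isomorphism types and admit free amalgamation. Let Γ be their Fraïssé limit, with underlying set ω. Thus:

- every finite levelled graph extending a finite subgraph C ⊆ Γ embeds into Γ over C;
- every isomorphism τ between finite subgraphs of Γ extends to an automorphism of Γ.

Fix one such extension ext(τ) for each τ.

A *d-mirror* is a pair (B, σ), where B ⊆ Γ is finite, σ is an automorphism of B with σ² = id, and σ fixes every point of B of level at most d.

**Lemma 2.** Let (B, σ) be a (d+1)-mirror.

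(a) If E ⊆ Γ is a finite set of points of level at most d, then σ ∪ id_E is an automorphism of B ∪ E.

(b) For every finite C with B ⊆ C ⊆ Γ, there is a d-mirror (B′, σ′) with C ⊆ B′ and σ ⊆ σ′.

*Proof.* (a) A point of E is related only to points of level at most d+1. All such points of B ∪ E are fixed.

(b) Let D = B ∪ {x ∈ C : ℓ(x) ≤ d}. By (a), σ extends by the identity to an automorphism τ of D. For each y ∈ C∖D take a new point y′ of the same level, and let B′ consist of C and these new points. Let σ′ agree with τ on D and exchange each y with y′.

On B′ take the edges of C together with their images under σ′. Then σ′ is an automorphism with square the identity. It fixes every point of level at most d.

If the image of an edge of C lies within C, both ends of that edge lie in D. The image is then already an edge of C, because τ is an automorphism. So C is an induced subgraph of B′. Embed B′ into Γ over C. ∎

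## 4. A graph and its groups

For each n fix distinct points a_n, b_n ∈ Γ of level n+3.

**Proposition 3.** There are a levelled graph X ⊇ Γ, groups 𝒢_n ≤ Aut(X) preserving {a_n, b_n}, and subgroups

𝒢_n ≥ H_{n,0} ≥ H_{n,1} ≥ ⋯

with the following properties. Here X⁰ is the set of points of level 0.

**(G0)** If x ≠ y have the same positive level, there is z with z ◁ x but not z ◁ y.

**(G1)** For each n, every point of X is fixed by some H_{n,j}. Every conjugate of H_{n,j} in 𝒢_n contains some H_{n,k}.

**(G2)** If j ≤ n and E ⊆ X⁰ is finite, some g ∈ H_{n,j} swaps a_n and b_n and fixes E pointwise.

**(G3)** For all n, j, k and all finite E ⊆ X, there is g ∈ H_{n,j} that fixes E ∩ gE pointwise and satisfies

[H_{n,j+1} : H_{n,j+1} ∩ gH_{n,k}g⁻¹] ≤ 2.

Property (G3) is the blurring property. An object fixed by H_{n,k}, however large k is, can be moved by H_{n,j} to one whose H_{n,j+1}-orbit has at most two elements. The rest of this section proves the proposition.

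### 4.1. Compressions

Let Aut(ℚ) be the group of order automorphisms of ℚ. For S ⊆ ℚ, write S_{≤q}, S_{<q}, S_{>q} for the indicated parts of S.

Let S be finite and q ∈ ℚ. Since ℚ_{>q} is a countable dense order without endpoints, there is π ∈ Aut(ℚ) that fixes ℚ_{≤q} pointwise and maps S_{>q} below min(S_{>q} ∪ {q+1}). Call π a *compression of S to q*. It satisfies

πS ⊆ ℚ_{<q+1}  and  S_{≤q} < π(S_{>q}) < S_{>q}.

### 4.2. An iterated ultrapower

Fix a nonprincipal ultrafilter U on ω, and write (Ui)ψ(i) for {i : ψ(i)} ∈ U. Let Ω be the set of functions u: ℚ → ω. A function or statement on Ω is *based on* I ⊆ ℚ if it depends only on u↾S for some finite S ⊆ I. All functions and statements on Ω considered below depend on finitely many coordinates.

A statement φ based on {q_1 < ⋯ < q_m} holds *almost everywhere* (a.e.) if

(U u(q_1)) (U u(q_2)) ⋯ (U u(q_m)) φ(u).

Adding unused coordinates does not affect this definition. The notion commutes with Boolean connectives and is invariant under Aut(ℚ).

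Let X be the set of classes [α], modulo equality a.e., of functions α: Ω → Γ whose level is a.e. constant. That constant is the level of [α]. Put [α] ◁ [β] if α(u) ◁ β(u) a.e. Constant functions embed Γ into X.

Let X[I] be the set of classes with a representative based on I. Write X_{≤q} = X[ℚ_{≤q}] and X_{<q} = X[ℚ_{<q}].

**Lemma 4.** Let [α] ∈ X.

(a) If α is based on ℚ_{<q}, then α(u) ∈ {0, …, u(q)} a.e.

(b) Suppose u ↦ B(u) is based on ℚ_{≤q}, each B(u) ⊆ Γ is finite, and α(u) ∈ B(u) a.e. Then [α] ∈ X_{≤q}.

(c) If S_0 < S_1 < S_2 are finite, then X[S_0 ∪ S_1] ∩ X[S_0 ∪ S_2] = X[S_0].

*Proof.* (a) The coordinate u(q) is quantified innermost, and U is nonprincipal.

(b) Split the relevant coordinates into those at most q, denoted v, and the others, denoted w. For a.e. v, we have α(v,w) ∈ B(v) for a.e. w. Since B(v) is finite, α(v,·) is then a.e. equal to a constant β(v). Set β(v) = 0 for the remaining v. Then [α] = [β].

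(c) Suppose α(v,w_1) = α′(v,w_2) a.e., where v, w_1, w_2 are the coordinates in S_0, S_1, S_2. For a.e. v there is a w_1 for which the equality holds for a.e. w_2. So α′(v,·) is a.e. constant for a.e. v, and [α′] ∈ X[S_0] as in (b). The reverse inclusion is clear. ∎

We use two kinds of automorphisms of X.

- Each π ∈ Aut(ℚ) acts by π[α] = [u ↦ α(u∘π)]. It maps X[I] onto X[πI]. If π fixes I pointwise, it fixes X[I] pointwise.
- Each function γ: Ω → Aut(Γ) based on a finite set S acts by γ[α] = [u ↦ γ(u)(α(u))]. It maps X_{≤q} onto itself whenever S ⊆ ℚ_{≤q}.

Call g ∈ Aut(X) *bounded* if both g and g⁻¹ map each X_{≤q} into some X_{≤r}. Both kinds of automorphisms above are bounded. Let 𝒢_n be the group of bounded automorphisms preserving {a_n, b_n}. Let K_{n,q} be the pointwise stabilizer of X_{≤q} in 𝒢_n.

### 4.3. The subgroups

Fix n. The set {a_n, b_n} with its transposition is an (n+2)-mirror. For u ∈ Ω, apply Lemma 2(b) successively for j = 0, …, n, always taking the first suitable mirror in a fixed enumeration. We obtain an increasing chain (B_{n,j}(u), σ_{n,j}(u)), j ≤ n, such that:

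- (B_{n,j}(u), σ_{n,j}(u)) is an (n+1−j)-mirror, hence a 1-mirror;
- σ_{n,j}(u) swaps a_n and b_n;
- {0, …, u(j)} ⊆ B_{n,j}(u);
- this mirror depends only on u(0), …, u(j).

Put B_{n,j} = {[α] ∈ X : α(u) ∈ B_{n,j}(u) a.e.}. The maps σ_{n,j}(u) induce an involution σ_{n,j} of B_{n,j}, and σ_{n,j} ⊆ σ_{n,j+1} for j < n. Lemma 4(a) and (b) give

X_{<j} ⊆ B_{n,j} ⊆ X_{≤j}.  (1)

Define

- H_{n,j} = {g ∈ 𝒢_n : g↾B_{n,j} ∈ {id, σ_{n,j}}} for j ≤ n;
- H_{n,j} = K_{n,j} for j > n.

These are subgroups. They decrease with j, by (1) and the coherence of the σ_{n,j}. Moreover, (1) gives the following for every j:

K_{n,j} ≤ H_{n,j};  (2)

the pointwise stabilizer of X_{<j} in H_{n,j} has index at most 2.  (3)

### 4.4. Verification of Proposition 3

**(G0).** Let x = [α] and y = [β]. By the extension property of Γ, for a.e. u there is a point z with z ◁ α(u) but not z ◁ β(u). Take the least such point as a function of u, using 0 where there is none. Its class is as required.

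**(G1).** Every point lies in X_{≤j} for some integer j > n, and is then fixed by H_{n,j}. Given g ∈ 𝒢_n and j, take an integer k > n with gX_{≤j} ⊆ X_{≤k}. Then

H_{n,k} = K_{n,k} ≤ gK_{n,j}g⁻¹ ≤ gH_{n,j}g⁻¹.

**(G2).** Write E = {[α_1], …, [α_m]}, and let E(u) be the set of those α_i(u) that have level 0. By Lemma 2(a), σ_{n,j}(u) ∪ id_{E(u)} is an automorphism of a finite subgraph of Γ. Put

γ(u) = ext(σ_{n,j}(u) ∪ id_{E(u)}).

This depends on finitely many coordinates. The induced automorphism of X is bounded, extends σ_{n,j}, and fixes E pointwise.

**(G3).** Choose a finite S ⊆ ℚ with k ∈ S and E ⊆ X[S]. Let π be a compression of S to j, and let g be its action on X. Then g ∈ K_{n,j} ≤ H_{n,j}. By Lemma 4(c),

E ∩ gE ⊆ X[S] ∩ X[πS] = X[S_{≤j}],

which g fixes pointwise.

By (2), gH_{n,k}g⁻¹ contains gK_{n,k}g⁻¹ = K_{n,πk}. Since πk < j+1, the latter group contains every element of 𝒢_n that fixes X_{<j+1} pointwise. The index bound follows from (3) for j+1. ∎

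## 5. An intermediate model

We use the standard theory of symmetric extensions, which requires only ZF in the ground model; see [10, §2]. A group acts on a forcing notion and carries a normal filter of subgroups. A name is *hereditarily symmetric* (HS) if it and, recursively, all names in it have stabilizers in the filter. The class HS is closed under the action. Its values under a generic filter form a transitive model of ZF containing the ground model. We have p ⊩ φ(ẋ) if and only if gp ⊩ φ(gẋ).

For a set or ordinal-indexed sequence A of names, A^• is the canonical name for the set or sequence of their values. The expression "ẏ ∈ Ẏ(ξ)" abbreviates "there is z with (ξ,z) ∈ Ẏ and ẏ ∈ z". We argue over a countable transitive V, with the usual translation into a relative consistency proof.

For e, f ∈ ω^ω, write e ≤* f if e(n) ≤ f(n) for all but finitely many n. Define e <* f similarly.

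**Proposition 5.** There is a symmetric extension M of V that satisfies AC_WO and contains a set 𝓘 ⊆ ω^ω such that, in M:

**(I1)** The zero function is in 𝓘, and e ≤* f ∈ 𝓘 implies e ∈ 𝓘.

**(I2)** Every f ∈ 𝓘 satisfies f(n) ≤ n for all but finitely many n.

**(I3)** For every ordinal-indexed family (f_ξ) in 𝓘, there is h ∈ 𝓘 with f_ξ <* h for all ξ.

*Proof.* A condition is a triple s = (F, m, φ), where F ⊆ ℚ is finite, |F| ≤ m < ω, and φ: F × m → ω satisfies φ(t,n) ≤ n. A condition (F′, m′, φ′) extends s if F′ ⊇ F, m′ ≥ m, φ′ ⊇ φ, and

φ′(t,n) < φ′(t′,n) whenever t < t′ are in F and m ≤ n < m′.

We can always increase m while keeping F fixed: in each new column, give t its position 0, …, |F|−1 in F. After increasing m, we can add any rational to F with a row of zeros. So a generic filter G_0 yields functions c_t ∈ ω^ω for t ∈ ℚ. It is forced that c_t(n) ≤ n for all n, and that c_t <* c_{t′} whenever t < t′.

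Let Aut(ℚ) act by moving rows. Let Fix(q) be the pointwise stabilizer of ℚ_{≤q}. Since πFix(q)π⁻¹ = Fix(πq), these subgroups generate a normal filter. Let M be the resulting symmetric extension.

The canonical names satisfy πċ_t = ċ_{πt}, so the set C = {c_t : t ∈ ℚ} belongs to M. In M put

𝓘 = {f ∈ ω^ω : f ≤* c for some c ∈ C}.

Then (I1) and (I2) hold. For the rest we use the following fact.

(†) For every condition s and all q, r ∈ ℚ, there is π ∈ Fix(q) such that πr < q+1 and πs is compatible with s.

To prove (†), extend s to s′ = (F, m, φ) with m ≥ 2|F|. Let π be a compression of F ∪ {r} to q. It fixes F ∩ πF pointwise. Thus the union of s′ and πs′ is a condition. It extends both, since it has no new columns.

*AC_WO.* Let (Y_ξ)_{ξ<λ} ∈ M be a family of nonempty sets, with an HS name Ẏ fixed by Fix(q). In V, for each pair (ξ,s) for which it is possible, choose an HS name fixed by Fix(q+1) that s forces into Ẏ(ξ). Enumerate the chosen names by an ordinal. The name for the sequence of their values is HS, so these values form a well-orderable set W in M.

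It suffices to show that W meets each Y_ξ. Take s ∈ G_0 and an HS name ẏ with s ⊩ ẏ ∈ Ẏ(ξ). Say ẏ is fixed by Fix(r). Given s′ ≤ s, apply (†) to s′, q, r. A common extension of s′ and πs′ forces πẏ ∈ Ẏ(ξ), and πẏ is fixed by Fix(q+1). So the conditions forcing a chosen name into Ẏ(ξ) are dense below s, and W meets Y_ξ.

*(I3).* Let the family have an HS name ḟ fixed by Fix(q). Given ξ, take r ∈ ℚ and s ∈ G_0 forcing ḟ(ξ) ≤* ċ_r. By (†), every s′ ≤ s has an extension forcing

ḟ(ξ) ≤* ċ_{πr} <* ċ_{q+1}

for some π. Hence f_ξ <* c_{q+1} for every ξ. ∎

## 6. Proof of Theorem A

Work in M. The objects of Proposition 3 belong to V, so they are well-orderable in M. Properties (G0)–(G3) remain true of them.

### 6.1. The symmetric system

Let ℙ be the set of finite partial functions from ω × X⁰ × ω to 2, ordered by reverse inclusion. For p ∈ ℙ, let E_n(p) be the finite set of x such that (n,x,i) ∈ dom p for some i.

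Let 𝒢 be the group of sequences g = (g_n) with g_n ∈ 𝒢_n and g_n = id for all but finitely many n. It acts on ℙ by

(gp)(n, g_n x, i) = p(n, x, i).

Both ℙ and 𝒢 belong to V and are therefore well-orderable.

For f ∈ 𝓘 put

H_f = {g ∈ 𝒢 : g_n ∈ H_{n,f(n)} for all n}.

We have H_e ∩ H_f = H_{max(e,f)}, and max(e,f) ∈ 𝓘 by (I1) and (I3). By (G1), each conjugate gH_f g⁻¹ contains H_{f′} for some finite modification f′ of f, and f′ ∈ 𝓘 by (I1). So the groups H_f generate a normal filter.

Let G be ℙ-generic over M, and let N be the resulting symmetric extension. Then N satisfies ZF.

### 6.2. N satisfies (R)

Define names ν_{n,x} by recursion on the level of x ∈ X:

- ν_{n,x} = {(p, ǐ) : p(n,x,i) = 1} if x ∈ X⁰;
- ν_{n,x} = {ν_{n,y} : y ◁ x}^• otherwise.

By induction, gν_{n,x} = ν_{n,g_n x}. By (G1), ν_{n,x} is fixed by H_f for some f that vanishes outside n. Such an f belongs to 𝓘. Hence all these names are HS. Write v_{n,x} for their values.

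If x ≠ y have the same level, then v_{n,x} ≠ v_{n,y}. At level 0 this follows from genericity. At higher levels it follows by induction from (G0). Thus

P_n = {v_{n,a_n}, v_{n,b_n}}

has two elements. The canonical name for (P_n)_{n<ω} is fixed by all of 𝒢, so the sequence belongs to N.

Suppose c ∈ N has infinite domain contained in ω, with c(n) ∈ P_n on its domain. Let ċ be an HS name for c fixed by H_f. By (I2), there is n ∈ dom c with f(n) ≤ n. Without loss of generality, some p ∈ G forces that ċ is a function with ċ(n) = ν_{n,a_n}.

By (G2), choose g_n ∈ H_{n,f(n)} that swaps a_n and b_n and fixes E_n(p) pointwise. Let g be g_n at coordinate n and the identity elsewhere. Then g ∈ H_f and gp = p. So p also forces ċ(n) = ν_{n,b_n}, a contradiction.

### 6.3. N satisfies MC_WO

Let (Y_ξ)_{ξ<λ} ∈ N be a family of nonempty sets, with an HS name Ẏ fixed by H_f. We construct one blurred enumeration that contains a witness for every ξ.

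**Step 1: choose witnesses in M.** Let D be the set of pairs (ξ,p) ∈ λ × ℙ such that p ⊩ ẏ ∈ Ẏ(ξ) for some HS name ẏ. The set D is well-orderable. By Collection and AC_WO in M, choose for each d = (ξ,p) ∈ D an HS name ẏ_d and a function e_d ∈ 𝓘 such that

p ⊩ ẏ_d ∈ Ẏ(ξ)  and  H_{e_d} fixes ẏ_d.

By (I3), there is h ∈ 𝓘 with f <* h and e_d <* h for all d ∈ D. After a finite modification of h, we may assume that h(n) ≥ f(n)+1 for every n.

**Step 2: form the blocks.** The set

𝒩 = {gẏ_d : g ∈ 𝒢, d ∈ D}

is a 𝒢-invariant set of HS names. It is well-orderable in M, being an image of 𝒢 × D. Hence we can enumerate the *finite* H_h-orbits in 𝒩 as (O_η)_{η<μ}.

Each name O_η^• is fixed by H_h. So the canonical name for the sequence of their values is HS. Its value (Z_η)_{η<μ} is a sequence of finite sets in N.

**Step 3: every Y_ξ meets some Z_η.** Fix ξ. Since Y_ξ ≠ ∅, there is p ∈ G with d = (ξ,p) ∈ D. It suffices to show that every p′ ≤ p has an extension forcing some member of some O_η into Ẏ(ξ).

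Put e = e_d. The set J = {n : e(n) > h(n)} is finite. For n ∈ J, apply (G3) with j = f(n), k = e(n) and E = E_n(p′), obtaining g_n ∈ H_{n,f(n)}. For n ∉ J put g_n = id. Then g ∈ H_f.

The conditions p′ and gp′ are compatible. Indeed, if (n,x,i) lies in both domains, then x ∈ E_n(p′) ∩ g_nE_n(p′). So g_n fixes x, and the two conditions agree at (n,x,i). Since g fixes Ẏ,

p′ ∪ gp′ ⊩ gẏ_d ∈ Ẏ(ξ).

It remains to show that gẏ_d has a finite H_h-orbit. This name is fixed by gH_e g⁻¹. We compare that group with H_h coordinate by coordinate.

- If n ∉ J, then g_n = id and H_{n,h(n)} ≤ H_{n,e(n)}.
- If n ∈ J, then H_{n,h(n)} ≤ H_{n,f(n)+1}. By (G3), the subgroup H_{n,h(n)} ∩ g_nH_{n,e(n)}g_n⁻¹ has index at most 2 in H_{n,h(n)}.

Therefore

[H_h : H_h ∩ gH_e g⁻¹] ≤ 2^{|J|}.

So the H_h-orbit of gẏ_d is finite and is one of the O_η. This proves the density claim.

By Lemma 1(a), applied in N, the family (Y_ξ) has a multiple choice function. Thus N satisfies MC_WO. By Lemma 1(c), N also satisfies DMC. This proves Theorem A. ∎

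## 7. Sharpness

This section is in ZF. Kirst and Zeng distinguish blurred dependent choice for relations with one input from a version with two inputs, and show that the Löwenheim–Skolem theorem implies the latter [11, §§7–8]. For our blurs, the two-input principle reads as follows.

**DMC²:** If A ≠ ∅ and T ⊆ A³ satisfies ∀x,y ∈ A ∃z ∈ A T(x,y,z), then some nonempty W ⊆ A with a blurred enumeration satisfies ∀x,y ∈ W ∃z ∈ W T(x,y,z).

**Theorem C (ZF).**

(a) The following are equivalent:

1. DC;
2. every structure for a countable language has an elementary substructure with a blurred enumeration;
3. DMC².

(b) AC_WO is equivalent to MC_WO + CC_fin.

(c) Multiple choice for families with linearly ordered index sets implies AC.

Thus in Theorem A, DMC cannot be replaced by DMC², and well-ordered index sets cannot be replaced by linearly ordered ones. Moreover, every model of ZF separating MC_WO from AC_WO must violate CC_fin. Part (c) and the next lemma are variants of the classical proof that MC implies AC [9, Theorem 9.1].

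Say that a set t *separates* a set s if t meets the symmetric difference x △ y for all distinct x, y ∈ s.

**Lemma 6.** If W separates itself, then a well-ordering of W is uniformly definable from any blurred enumeration of W.

*Proof.* Order W first by rank, and then by the first block in which an element occurs. Only finite ties remain. Break them by recursion on rank: put x before y if the least element of (x △ y) ∩ W belongs to y. That set is nonempty and consists of elements of lower rank. This is a lexicographic comparison, so it linearly orders each tie. ∎

**Lemma 7.** Assume DMC² and multiple choice for families indexed by the ordinal λ. Then every family (F_ξ)_{ξ<λ} of nonempty finite sets has a choice function.

*Proof.* Take a transitive set L that includes every F_ξ. Let A be the set of sequences (s_ξ)_{ξ<λ} of finite sets with F_ξ ⊆ s_ξ ⊆ L. Let T(s,s′,s″) say that s″_ξ separates s_ξ ∪ s′_ξ for every ξ.

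Given s, s′ ∈ A and ξ, transitivity of L provides a finite set between F_ξ and L that separates s_ξ ∪ s′_ξ. Use multiple choice to select finitely many such sets for each ξ, and take their union. This gives s″ ∈ A with T(s,s′,s″).

Let W ⊆ A be given by DMC², with blurred enumeration (w_η). For each ξ, the set W_ξ = ⋃_{s∈W} s_ξ includes F_ξ and separates itself. It has the blurred enumeration (⋃_{s∈w_η} s_ξ)_η. Lemma 6 well-orders all the W_ξ uniformly. Choose the least element of each F_ξ. ∎

*Proof of Theorem C.* (a) DC gives countable elementary substructures by the usual downward Löwenheim–Skolem argument (see [11, §4]), so 1 implies 2. Applying 2 to the structure (A,T) gives 3.

Assume DMC². Ignoring the second input and using Lemma 1(b), we obtain DMC. To obtain CMC, let (Y_n) be a countable family of nonempty sets. Apply DMC to its finite choice sequences under proper extension. The entries of the resulting sequences form a set with a blurred enumeration that meets every Y_n, so Lemma 1(a) applies.

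Lemma 7 now gives CC_fin. Finally, let (S_k) be given by DMC for a serial relation. By CC_fin we can choose a linear order on each S_k. Taking least successors yields an infinite path. So DC holds.

(b) The forward implication is immediate. Conversely, MC_WO + CC_fin gives DC, by Lemma 1(c) and the last paragraph. Hence DMC² holds by (a). Given an ordinal-indexed family of nonempty sets, pass to nonempty finite subsets by MC_WO and apply Lemma 7.

(c) Let L be a linearly ordered set. By Hartogs' theorem, the injective ordinal-indexed sequences in L that are not onto L form a set. Order this set lexicographically, with initial segments first. For each such sequence, select a nonempty finite set of unused elements and take its least member. Transfinite recursion then well-orders L. In particular, the power set of every ordinal is well-orderable. In ZF this implies AC [9, Theorem 9.1]. ∎
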